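\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\vol}{vol}
\newcommand{\pf}{\noindent\textit{Proof: }}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{A Griffiths curvature theorem for Berkovich spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
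For a projective family of $n$-dimensional varieties over a non-archimedean curve, the monodromy pairing defines a seminorm on the top cohomology of the Berkovich fibers. We prove that $\|\gamma\|^{-2/n}$ is superharmonic for every flat section $\gamma$ of nonzero seminorm, in equal and in mixed characteristic. We give applications to a Schwarz lemma, to finiteness of monodromy and to Alexandrov--Fenchel inequalities for skeleta.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f:X\to C$ be a smooth projective family over a complex curve and $\gamma$ be a flat section of its cohomology. Recall that, as a consequence of Griffiths' curvature formula \cite{Gr}, the logarithm of the Hodge norm of $\gamma$ is subharmonic. The same formula is responsible for the Schwarz lemma for period maps and for the theorem of the fixed part \cite{Sc}.

Now, let $K$ be a complete discretely valued field with valuation $v$ and algebraically closed residue field $k$. The characteristics of $K$ and $k$ are arbitrary. Over such a field the role of the Hodge metric is played by the monodromy pairing. Namely, let $Y$ be a projective variety of dimension $n$ with semistable reduction. Its Berkovich space retracts onto a polyhedral complex $\Delta$, the \textit{skeleton}. The $n$-th power of the monodromy operator induces on $H_n(\Delta,\bR)$ a multiple of the form
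$$Q(c)=\sum_{\dim\sigma=n}\vol(\sigma)\,c_\sigma^2$$
(see \cite{HK}, \cite{MZ}). We call the dual norm on $H^n(\Delta,\bR)$ the \textit{monodromy norm}. Using alterations, one obtains a seminorm for any smooth projective $Y$ (see Section 2).

One can ask whether Griffiths' theorem survives in this setting. For curves it amounts to the positivity of the N\'eron--Tate height (compare \cite{Zh}, \cite{BHJ}). In residue characteristic zero, inequalities of this kind can be extracted from the theory of nilpotent orbits \cite{Sc}, \cite{CKS}. In residue characteristic $p$ the usual replacement for Hodge theory is the standard conjecture of Hodge type for the strata of the special fiber. It is either assumed, as in \cite{BGS} and \cite{Sa}, or verified for special strata, as in \cite{It}. In this article we answer the question for the monodromy norm, in all dimensions and without any hypothesis on the reduction.

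\begin{thm}\label{main}
Let $C$ be a smooth connected curve over $K$. Let $f:X\to C$ be a flat projective morphism whose generic fiber is smooth and geometrically connected of dimension $n\geq1$. Let $U\subset C^{\an}$ be a connected open subset and $\gamma\in H^n(f^{-1}(U),\bR)$. For a point $x\in U$ of type $2$ denote by $\|\gamma\|_x$ the monodromy seminorm of the restriction of $\gamma$ to the geometric fiber over $x$.

Then $x\mapsto\|\gamma\|_x$ extends to a continuous function on $U$. Either this function is identically zero, or $\|\gamma\|^{-2/n}$ is superharmonic. In the second case $\log\|\gamma\|$ is subharmonic.
\end{thm}

Here subharmonicity is understood in the sense of Thuillier \cite{Th}.

\begin{example}\label{tate}
Let $X_q=E_q^n$ be the $n$-th power of the Tate curve. The skeleton is the torus $(\bR/v(q)\bZ)^n$. For its orientation class we get $\|\gamma\|^{-2/n}=v(q)$, which is harmonic. So $2/n$ cannot be replaced by a larger exponent. More generally, suppose that the skeleta are closed oriented $n$-manifolds, as for Kulikov degenerations of K3 surfaces of type III. Then the theorem says that the $n$-th root of the volume of the skeleton is superharmonic.
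\end{example}

As in the complex case, we get a Schwarz lemma and a rigidity theorem.

\begin{cor}\label{schwarz}
Suppose that $U$ is an annulus $a<v(t)<b$ and that $\|\gamma\|$ is not identically zero. Denote by $\|\gamma\|_r$ its value at the point of the skeleton of $U$ with $v(t)=r$. Then for $a<r<s<b$ we have
$$\Big(\frac{r-a}{s-a}\Big)^{n/2}\ \leq\ \frac{\|\gamma\|_s}{\|\gamma\|_r}\ \leq\ \Big(\frac{b-r}{b-s}\Big)^{n/2}.$$
\end{cor}

\begin{cor}\label{finite}
Suppose that $C$ is projective, $1\leq q\leq n$ and $\ell\neq\mathrm{char}\,k$. Let $V$ be a local system of lattices on the topological space $C^{\an}$ together with a map $V\to R^qf_*\bZ$. Suppose that at all points of type $2$ the stalks of $V$ inject into the $\ell$-adic cohomology of the geometric fibers. Then the monodromy group of $V$ is finite.
\end{cor}

We also prove a local version of Theorem \ref{main} for degenerations with any number of parameters (Theorem \ref{cone}). It implies that the volume of the skeleton satisfies the Alexandrov--Fenchel inequalities whenever the skeleton is a closed connected oriented $n$-manifold (Corollary \ref{AF}).

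Note that the cohomology of a Berkovich space is only the part of weight zero of the $\ell$-adic cohomology. We prove nothing about the monodromy pairings in intermediate weights.

Let us outline the proof. After an alteration, $\|\gamma\|$ becomes a function on a metric graph, and the skeleta of the fibers are glued from products of simplices. We have to prove concavity along the edges of the graph and an inequality for the slopes at its vertices.

On an edge, we show that the sum of the Hessians of the volumes of all cells is, up to sign, a sum of self-intersections of divisors on the two-dimensional strata of one fiber (Proposition \ref{bochner}). This is a Bochner formula in the spirit of Garland \cite{Ga}. The idea of combining harmonic representatives with positivity on the strata goes back to \cite{GN} and \cite{BGS}.

At a vertex, the one-dimensional strata of the fibers sweep out surfaces. We show that the sum of the slopes is a negative combination of N\'eron--Tate heights on these surfaces (Proposition \ref{vertex}). To do so we have to lift cycles from the vertex to the adjacent edges with the least possible energy. The obstructions to such a lifting vanish by the equality case of the Bochner formula. Thus the only positivity we use for algebraic cycles is the Hodge index theorem for surfaces.

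\section{The monodromy norm}

\subsection*{Weighted complexes.}
Let $\Delta$ be a finite regular cell complex of dimension at most $n$, with a positive number $\vol(\sigma)$ attached to each cell. We fix orientations of the cells and denote by $[\sigma:\tau]$ the incidence numbers. All chains and cochains are real. Note that $H_n(\Delta)$ is the space of $n$-cycles, and $Q(c)=\sum\vol(\sigma)c_\sigma^2$ is a positive definite form on it. The dual norm on $H^n(\Delta)$ is given, for $\gamma\neq0$, by
\begin{equation}\label{min}
\|\gamma\|^{-2}=\min\{\,Q(c)\ |\ c\in H_n(\Delta),\ \langle\gamma,c\rangle=1\,\}.
\end{equation}
In what follows the cells are rational polytopes and $\vol$ is the lattice volume (a point has volume $1$). In this case $Q$ does not change under subdivisions.

\subsection*{Semistable varieties.}
Let $F$ be a complete discretely valued extension of $K$ with uniformizer $\varpi$. Let $Y/F$ be smooth projective of pure dimension $n$. Suppose that $Y$ has a projective strictly semistable model with geometrically irreducible strata. Let $\Delta$ be the dual complex. We identify its cells with the simplices $\{u_i\geq0,\ \sum u_i=v(\varpi)\}$. By \cite{Be} the geometric Berkovich space $Y^{\an}_{\bar F}$ retracts onto $\Delta$. So we get a norm on $H^n(Y^{\an}_{\bar F},\bR)$.

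\begin{lem}\label{degree}
Let $Y/F$ and $Y'/F'$ be as above, with $F'/F$ finite. Let $p:Y'\to Y_{F'}$ be generically finite of degree $d$ over each component. Then $\|p^*\gamma\|^2=d\,\|\gamma\|^2$.
\end{lem}

\pf We may assume that $\gamma$ is rational. Fix $\ell\neq\mathrm{char}\,k$ and a generator of $\bZ_\ell(1)$. Let $N_F$ be the logarithm of monodromy on $H=H^n_{et}(Y_{\bar F},\bQ_\ell)$. The operator $N=v(\varpi)N_F$ does not change under finite extensions of $F$.

We use the following standard description, which comes from the weight spectral sequence (\cite{RZ}, \cite{Na}; see also Section 7 of \cite{HK}). The natural map $H^n(\Delta,\bQ_\ell)\to H$ is injective. Its Poincar\'e dual is a surjection $H\to H_n(\Delta,\bQ_\ell)$. Up to sign, $N_F^n$ is the composition
$$H\to H_n(\Delta,\bQ_\ell)\to H^n(\Delta,\bQ_\ell)\to H,$$
where the middle map considers a chain as a cochain.

Each $n$-simplex has volume $v(\varpi)^n/n!$. Hence there is $\xi\in H$ with $N^n\xi=\gamma$, and for any such $\xi$ we have
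$$\|\gamma\|^2=\pm\, n!\int_Y\gamma\cup\xi .$$
It remains to note that $p^*$ commutes with $N$ and multiplies the integral by $d$. $\square$

\begin{defn}
Let $Y/F$ be smooth, projective and geometrically connected. By \cite{dJ} there is an alteration $p:Y'\to Y_{F'}$ with $Y'$ as above. For $\gamma\in H^n(Y^{\an}_{\bar F},\bR)$ we define the \textit{monodromy seminorm} by
$$\|\gamma\|^2:=\|p^*\gamma\|^2/\deg p.$$
\end{defn}

Any two such alterations are dominated by a third one. So by Lemma \ref{degree} the seminorm does not depend on $p$. In Theorem \ref{main} we apply this definition to the completed residue field $F=\mathcal H(x)$, which is discretely valued if $x$ has type $2$.

\section{Polystable families}

\subsection*{Cells and strata.}
Let $S$ be an fs log scheme with structure map $\alpha:\cM_S\to\cO_S$.

\begin{defn}
A projective morphism of log schemes $W\to S$ of pure relative dimension $n$ is called \textit{polystable} if the following two conditions hold.
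\begin{enumerate}
\item \'Etale locally $W$ is smooth and strict over
$$\mathrm{Spec}\ \cO_S[x_{ji}]\big/\big(x_{j0}\cdots x_{ja_j}-\alpha(m_j)\big)_{j},$$
for some sections $m_j$ of $\cM_S$. Here the log structure is generated by $\cM_S$ and the $x_{ji}$, with relations $\sum_ix_{ji}=m_j$ in additive notation.
\item The irreducible components of the geometric fibers are smooth.
\end{enumerate}
\end{defn}

This notion is stable under base change. Suppose that $S$ is a log point over an algebraically closed field, with characteristic monoid $P$. Let $y:P\to\bR_{\geq0}$ be a homomorphism which is positive on $P\setminus0$. We will call such $y$ \textit{positive}. The closed strata of $W$ are smooth projective varieties. To a stratum whose generic point has the local model above, with all $x_{ji}=0$ and all $a_j\geq1$, we attach the cell
$$\tau=\prod_j\Big\{(u_{j0},\dots,u_{ja_j})\ \Big|\ u_{ji}\geq0,\ \sum_iu_{ji}=l_j\Big\},\qquad l_j=y(m_j).$$
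We call $l_j$ the \textit{sizes} of $\tau$ and denote the closed stratum by $Z_\tau$. So $\dim\tau+\dim Z_\tau=n$. The cells form a regular complex $\Delta(y)$ whose combinatorial type $\Delta$ does not depend on $y$. We write $Q_y$ and $\|\cdot\|_y$ for the corresponding form and norm.

Let us consider
$$\vol(\tau)=\prod_j\frac{l_j^{a_j}}{a_j!}$$
as a polynomial in the sizes, and put $\partial_j=\partial/\partial l_j$. The facets of $\tau$ are $\tau_{ji}=\{u_{ji}=0\}$, and
\begin{equation}\label{facet}
\vol(\tau_{ji})=\partial_j\vol(\tau).
\end{equation}

\subsection*{Line bundles.}
A section $m$ of the characteristic sheaf $\overline{\cM}^{gr}$ defines a line bundle $\cO(m)$, additively in $m$. We normalize it so that a local equation of a Cartier divisor $D$ gives $\cO(D)$. Each $x_{ji}$ defines a section of $\overline{\cM}$ along $Z_\tau$, and it is a local equation of $Z_\tau$ in $Z_{\tau_{ji}}$. So
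\begin{equation}\label{normal}
\cO(x_{ji})|_{Z_\tau}\ \text{is the normal bundle of}\ Z_\tau\ \text{in}\ Z_{\tau_{ji}}.
\end{equation}

Let $\dim\tau=n-1$, so that $Z_\tau$ is a curve. An $n$-cell containing $\tau$ is obtained either by adding a vertex to one factor of $\tau$ or by multiplying $\tau$ by a segment. Denote by $t_j(\tau)$ the number of $n$-cells obtained by adding a vertex to the $j$-th factor. We have the following form of the triple point formula.

\begin{lem}\label{triple}
For each factor $j$ of $\tau$ we have $\ \sum_i(Z_\tau^2)_{Z_{\tau_{ji}}}+t_j(\tau)=0$.
\end{lem}

\pf The section $x'=m_j-\sum_ix_{ji}$ of $\overline{\cM}|_{Z_\tau}$ is zero outside the $t_j(\tau)$ points in question. At each of these points it is the additional variable of the $j$-th factor, which is a local coordinate on $Z_\tau$. So $\deg\cO(x')=t_j(\tau)$. The bundle $\cO(m_j)$ comes from the log point and hence is trivial. Now use \eqref{normal}. $\square$

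\subsection*{Polystable models.}
By a \textit{base} we mean a regular surface $\cS$, flat and projective over $\cO_K$, with the log structure defined by a strict normal crossing divisor $E$ which contains the special fiber. A polystable family over $\cS$ is called \textit{split} if its strata over the generic point of each vertical component of $E$ are geometrically irreducible.

\begin{prop}\label{model}
Let $f:X\to C$ be as in Theorem \ref{main}, with $C$ projective. After a finite extension of $K$ there are a finite cover $C'\to C$ by a smooth curve, a base $\cS$ with generic fiber $C'$, and a split polystable family $\cX\to\cS$ whose generic fiber maps to $X\times_C\mathrm{Spec}\,K(C')$ by a generically finite surjection.
\end{prop}

\pf Choose a projective model of $f$ over $\cO_K$. By de Jong's theorem, in the form of \cite[Theorem 3.5]{IT}, projective alterations of the source and the target make it a log smooth morphism $\cX_1\to\cS_1$ of regular schemes with strict normal crossing divisors containing the special fibers. Let $\Sigma\to B$ be the induced map of cone complexes.

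By \cite[Theorem 2.7]{ALT} there are a projective subdivision $B'$ of $B$, equipped with sublattices of finite index, and a projective subdivision $\Sigma'$ of the pullback of $\Sigma$, such that $\Sigma'\to B'$ is semistable. This means that all cones are regular, cones map onto cones, and the generator of each ray maps to the generator of a ray or to zero.

Extract roots of a sufficiently divisible order from local equations of the boundary of $\cS_1$, normalize, blow up and resolve. We get a base $\cS\to\cS_1$ whose cone complex maps to $B'$ compatibly with the lattices. Let $\cX$ be the log blow-up of the fs fiber product $\cX_1\times_{\cS_1}\cS$ defined by $\Sigma'$. Remove from its log structure the free generators given by the rays which map to zero. The result has the local form (1). Condition (2) holds because different vertices of a cell lie in the interiors of different cones of $\Sigma'$.

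Finally, take one more finite cover of $\cS$ which makes the strata geometrically irreducible over the generic points of the special fiber. Extend $K$ so that the normalized generic fiber is smooth, and resolve. The new components are contracted to closed points, and $k$ is algebraically closed. So the family is split. $\square$

\section{A Bochner formula}

In this section and the next one $W$ is polystable of dimension $n$ over a log point, $y$ is positive and $L$ is an ample line bundle on $W$. The letters $\sigma,\tau,\rho$ denote cells of dimension $n$, $n-1$, $n-2$. So $Z_\sigma$ is a point, $Z_\tau$ is a curve and $Z_\rho$ is a surface.

\subsection*{The formula.}
Let $\beta$ be an $(n-1)$-cochain. Put $h_\tau=\beta_\tau/\vol(\tau)$. For each $\sigma$ we define a vector $h(\sigma)$ in the space of sizes of $\sigma$, and for each $\rho$ a real divisor $D_\rho$ on $Z_\rho$:
$$h(\sigma)_j=\sum_i[\sigma:\sigma_{ji}]\,h_{\sigma_{ji}},\qquad\quad D_\rho=\sum_{\tau\supset\rho}[\tau:\rho]\,h_\tau Z_\tau .$$
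Denote by $A_\sigma$ and $B_\sigma$ the differential and the Hessian of the polynomial $\vol(\sigma)$:
$$A_\sigma(\xi)=\sum_j\xi_j\,\partial_j\vol(\sigma),\qquad B_\sigma(\xi,\xi')=\sum_{j,j'}\xi_j\xi'_{j'}\,\partial_j\partial_{j'}\vol(\sigma).$$
We write $A_\sigma(h)$ for $A_\sigma(h(\sigma))$, and similarly for $B_\sigma$. By \eqref{facet} the coboundary of $\beta$ is
\begin{equation}\label{cob}
(\delta\beta)_\sigma=A_\sigma(h).
\end{equation}
Since $\vol(\sigma)$ is a monomial,
\begin{equation}\label{local}
A_\sigma(\xi)=0\quad\Longrightarrow\quad B_\sigma(\xi,\xi)=-\vol(\sigma)\sum_ja_j\,\xi_j^2/l_j^2\ \leq\ 0 .
\end{equation}

\begin{prop}\label{bochner}
For any $\beta$ we have
$$\sum_\sigma B_\sigma(h,h)+\sum_\rho\vol(\rho)\,D_\rho^2=0.$$
\end{prop}

\pf Expand both sums in the variables $h_\tau$.

Firstly, let $\tau=\sigma_{ji}$ and $\tau'=\sigma_{j'i'}$ be different facets of $\sigma$. The ordered pair $(\tau,\tau')$ contributes to $B_\sigma(h,h)$ the term
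$$[\sigma:\tau][\sigma:\tau']\,h_\tau h_{\tau'}\,\partial_j\partial_{j'}\vol(\sigma).$$
If the facets are disjoint then $j=j'$ and $a_j=1$, so this term is zero. Otherwise they meet in a cell $\rho$, and $\partial_j\partial_{j'}\vol(\sigma)=\vol(\rho)$ by \eqref{facet}. In this case $Z_\sigma$ is a transversal intersection point of $Z_\tau$ and $Z_{\tau'}$ on $Z_\rho$. It contributes to the second sum the term
$$\vol(\rho)\,[\tau:\rho][\tau':\rho]\,h_\tau h_{\tau'}.$$
The two terms cancel because $[\sigma:\tau][\tau:\rho]+[\sigma:\tau'][\tau':\rho]=0$. Every intersection point of two different curves $Z_\tau,Z_{\tau'}\subset Z_\rho$ arises in this way.

It remains to compute the coefficient of $h_\tau^2$. If $\sigma$ is the product of $\tau$ and a segment then it contributes zero. If $\sigma$ is obtained by adding a vertex to the $j$-th factor of $\tau$ then it contributes $\partial_j^2\vol(\sigma)=\partial_j\vol(\tau)$. The facet $\rho=\tau_{ji}$ contributes $\partial_j\vol(\tau)\cdot(Z_\tau^2)_{Z_\rho}$. So the coefficient equals
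$$\sum_j\partial_j\vol(\tau)\Big(t_j(\tau)+\sum_i(Z_\tau^2)_{Z_{\tau_{ji}}}\Big),$$
which is zero by Lemma \ref{triple}. $\square$

\subsection*{Minimal cochains.}
We will say that $\beta$ is \textit{minimal} if it minimizes the positive definite form
$$\sum_\tau(L\cdot Z_\tau)\,\beta_\tau^2/\vol(\tau)$$
among the cochains which differ from $\beta$ by a coboundary. Every cochain differs by a coboundary from a minimal one.

\begin{lem}\label{minimal}
Let $\beta$ be minimal. Then $\sum_\sigma B_\sigma(h,h)\geq0$. If, in addition, $\delta\beta=0$ then all $D_\rho$ are numerically trivial.
\end{lem}

\pf Minimality means that $\sum_\tau[\tau:\rho](L\cdot Z_\tau)h_\tau=0$ for each $\rho$, that is, $L\cdot D_\rho=0$. By the Hodge index theorem $D_\rho^2\leq0$, with equality only if $D_\rho$ is numerically trivial. So the first statement follows from Proposition \ref{bochner}.

If $\delta\beta=0$ then each $B_\sigma(h,h)\leq0$ by \eqref{cob} and \eqref{local}. Hence both sums in Proposition \ref{bochner} vanish, and $D_\rho^2=0$ for all $\rho$. $\square$

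\medskip
Let $W'\subset W$ be an effective Cartier divisor transversal to all strata. Then $W'$ is polystable of dimension $n-1$. Denote its complex by $\Delta'$. The natural map $\iota:\Delta'\to\Delta$ is an isomorphism on each cell.

\begin{cor}\label{orth}
Let $n\geq2$ and $\beta$ be a minimal cocycle. Let $b$ be an $(n-1)$-chain on $\Delta'$ which is orthogonal to all $(n-1)$-cycles with respect to the form $\sum\vol(\tau')b_{\tau'}^2$. Then $\langle\beta,\iota_*b\rangle=0$.
\end{cor}

\pf Orient the cells of $\Delta'$ using $\iota$, and consider the chain $z=\sum h_{\iota(\tau')}\tau'$. An $(n-2)$-cell $\rho'$ over $\rho$ corresponds to a component $Z_{\rho'}$ of the curve $W'\cap Z_\rho$. The coefficient of $\rho'$ in $\partial z$ is $D_\rho\cdot Z_{\rho'}$, which is zero by Lemma \ref{minimal}. So $z$ is a cycle, and $\langle\beta,\iota_*b\rangle=\sum\vol(\tau')z_{\tau'}b_{\tau'}=0$. $\square$

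\section{Concavity on the monodromy cone}

Let $y$ move along a line in the cone of positive homomorphisms. We denote by a prime the derivative along this line. Note that all sizes are linear functions of $y$.

\begin{prop}\label{curv}
Let $c\in H_n(\Delta)$. Define $u\in H_n(\Delta)$ by the condition $Q(u,z)=Q'(c,z)$ for all $z\in H_n(\Delta)$. Then
$$Q''(c,c)\leq\frac{n-1}{n}\,Q(u,u).$$
\end{prop}

\pf For each $\sigma$ let $l$ be the vector of its sizes, and put
$$\eta(\sigma)=c_\sigma\,l'-\frac{u_\sigma}{n}\,l .$$
By Euler's formula $A_\sigma(\eta)=c_\sigma\vol(\sigma)'-u_\sigma\vol(\sigma)$. By the choice of $u$, this $n$-cochain vanishes on all cycles. So it equals $\delta\beta$ for some $\beta$, and we can take $\beta$ minimal. By \eqref{cob} we have $A_\sigma(\eta-h)=0$. So \eqref{local} gives
\begin{equation}\label{three}
\sum_\sigma B_\sigma(\eta,\eta)-2\sum_\sigma B_\sigma(\eta,h)+\sum_\sigma B_\sigma(h,h)\leq0 .
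\end{equation}
The last sum is nonnegative by Lemma \ref{minimal}. The middle sum vanishes. Indeed, by \eqref{facet} and Euler's formula it equals
$$\sum_\tau h_\tau\sum_{\sigma\supset\tau}[\sigma:\tau]\Big(c_\sigma\vol(\tau)'-\frac{n-1}{n}\,u_\sigma\vol(\tau)\Big),$$
and both $c$ and $u$ are cycles. Hence the first sum in \eqref{three} is nonpositive. Finally,
$$B_\sigma(\eta,\eta)=c_\sigma^2\vol(\sigma)''-2\,\frac{n-1}{n}\,c_\sigma u_\sigma\vol(\sigma)'+\frac{n-1}{n}\,u_\sigma^2\vol(\sigma).$$
It remains to sum over $\sigma$ and use $Q'(c,u)=Q(u,u)$. $\square$

\begin{thm}\label{cone}
For any nonzero $\gamma\in H^n(\Delta)$ the function $y\mapsto\|\gamma\|_y^{-2/n}$ is concave on the cone of positive homomorphisms.
\end{thm}

\pf Put $\varphi=\|\gamma\|^2$. At a given point let $c$ be the cycle with $Q(c,-)=\gamma$, and let $u$ be as above. Differentiating the inverse of $Q$ we get
$$\varphi=Q(c,c),\qquad\varphi'=-Q(c,u),\qquad\varphi''=2Q(u,u)-Q''(c,c).$$
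So, by Proposition \ref{curv} and the Cauchy--Schwarz inequality,
\begin{equation}\label{ode}
\varphi\varphi''\geq\Big(1+\frac1n\Big)\varphi'^2 .
\end{equation}
This is equivalent to $(\varphi^{-1/n})''\leq0$. $\square$

\begin{cor}\label{AF}
Suppose that $n\geq2$ and $H_n(\Delta)$ is spanned by one cycle $c\neq0$. Let $M$ be the symmetric multilinear form with $M(y,\dots,y)=Q_y(c)$. Then for all positive $y_1,\dots,y_n$ we have
$$M(y_1,y_2,y_3,\dots,y_n)^2\geq M(y_1,y_1,y_3,\dots,y_n)\,M(y_2,y_2,y_3,\dots,y_n).$$
\end{cor}

\pf For each cell replace the polynomial $\vol$ with its derivative in the directions $y_3,\dots,y_n$. For cells of dimension $n,n-1,n-2$ we get positive weights of degree $2,1,0$. They still satisfy \eqref{facet}, which is the only property of volumes used in Proposition \ref{bochner}. The inequality in \eqref{local} also remains true: it is the classical Alexandrov--Fenchel inequality for products of simplices. So the proof of Proposition \ref{curv} applies, with the degree $n$ in Euler's formula replaced by $2$. For $m(y)=M(y,y,y_3,\dots,y_n)$ it gives $2mm''\leq m'^2$. Apply this at the point $y_1$ in the direction $y_2$. $\square$

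\section{Slopes at a vertex}

Let $\cX\to\cS$ be a split polystable family over a base and $E_0$ be a vertical component of $E$. Let $p$ run over the points where $E_0$ meets the other components of $E$. The cone of $\cS$ at $p$ has a basis $e_0,e_p$, given by the orders of vanishing along $E_0$ and along the second branch. Denote by $\Delta$ the complex of the fiber over the generic point of $E_0$, with volumes computed at $e_0$. Denote by $\Delta_p$ the complex of the fiber over $p$.

In this section $\tau$ is a cell of $\Delta$ of any dimension and $Z_\tau$ is the closure in $\cX$ of the corresponding stratum. The family is split, so the fibers of $Z_\tau\to E_0$ are connected.

\subsection*{Thick and thin factors.}
We call a factor of a cell of $\Delta_p$ \textit{thick} if its size is positive at $e_0$ and \textit{thin} otherwise. Let $t$ be a local coordinate on $E_0$ at $p$. Over $E_0$ a thick factor has the equation $\prod_ix_{ji}=0$. A thin factor has, up to a unit, the equation $\prod_ix_{ji}=t^{l_j(e_p)}$.

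It follows that the fiber $Z_{\tau,p}$ is polystable of dimension $n-\dim\tau$ with respect to the thin factors. Let $\Gamma_\tau$ be its complex, with volumes computed at $e_p$. If $\tau$ is a facet of $\tau'$ then $Z_{\tau',p}$ is a divisor in $Z_{\tau,p}$ transversal to the strata. So we have the map $\iota:\Gamma_{\tau'}\to\Gamma_\tau$.

The cells of $\Delta_p$ are the products $\tau\times\theta$, where $\theta$ is a cell of $\Gamma_\tau$. The projections to the first factor give the \textit{collapse map} $\kappa:\Delta_p\to\Delta$. An $n$-chain on $\Delta_p$ is a collection of top-dimensional chains $c_\tau$ on the complexes $\Gamma_\tau$. It is a cycle if and only if for all $\tau$
\begin{equation}\label{cycle}
(-1)^{\dim\tau}\,\partial c_\tau+\sum_{\tau'}[\tau':\tau]\,\iota_*c_{\tau'}=0,
\end{equation}
where $\tau'$ runs over the cells having $\tau$ as a facet. Put $|c_\tau|^2=\sum_\theta\vol(\theta)c_{\tau,\theta}^2$. At the point $y=e_0+\varepsilon e_p$ we have
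\begin{equation}\label{expand}
Q_y\big((c_\tau)\big)=\sum_\tau\varepsilon^{\,n-\dim\tau}\,\vol_y(\tau)\,|c_\tau|^2 .
\end{equation}

\subsection*{Lifting of cycles.}
If $\dim\tau=n$ then $\Gamma_\tau$ is a point, and the numbers $c_\tau$ form the image of the chain under $\kappa_*$. If $\dim\tau=n-1$ then $\Gamma_\tau$ is a connected graph. For $c\in H_n(\Delta)$ the sum in \eqref{cycle} is then a $0$-chain of degree zero, so the equation has a solution $c_\tau$. We denote by $\mathcal E_{\tau,p}(c)$ the minimum of $|c_\tau|^2$ over all solutions.

\begin{lem}\label{lift}
There is a linear section of $\kappa_*:H_n(\Delta_p)\to H_n(\Delta)$ such that the lift of any $c$ satisfies $|c_\tau|^2=\mathcal E_{\tau,p}(c)$ for all $\tau$ of dimension $n-1$.
\end{lem}

\pf We construct $c_\tau$ by induction on $d=n-\dim\tau$. For $d\geq1$ we take the solution of \eqref{cycle} with the least norm. It depends linearly on $c$ and is orthogonal to all $d$-cycles of $\Gamma_\tau$. We only have to check that a solution exists for $d\geq2$.

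Put $z=\sum[\tau':\tau]\iota_*c_{\tau'}$. The equations \eqref{cycle} for the cells $\tau'$, together with $\partial^2=0$ in $\Delta$, show that $z$ is a $(d-1)$-cycle. Any class in $H^{d-1}(\Gamma_\tau)$ is represented by a minimal cocycle $\beta$. Apply Corollary \ref{orth} to the divisors $Z_{\tau',p}\subset Z_{\tau,p}$. We get $\langle\beta,\iota_*c_{\tau'}\rangle=0$ for each $\tau'$. So $z$ is a boundary. $\square$

\medskip
In particular, $\kappa^*$ is injective on $H^n$. Fix a nonzero $\gamma\in H^n(\Delta)$. Define a function $G$ on the cones around $e_0$ by $G(y)=\|\gamma\|_y^{-2}$ on the ray of $e_0$ and $G(y)=\|\kappa^*\gamma\|_y^{-2}$ inside the cones. Let $c\in H_n(\Delta)$ be the cycle which gives the minimum in \eqref{min} at $e_0$.

\begin{lem}\label{deriv}
The function $G$ is continuous at $e_0$ and has the one-sided derivatives
$$\partial_{e_p}G=\sum_{\dim\sigma=n}c_\sigma^2\,\partial_{e_p}\vol(\sigma)+\sum_{\dim\tau=n-1}\vol(\tau)\,\mathcal E_{\tau,p}(c).$$
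\end{lem}

\pf The right hand side is the value at $c$ of a quadratic form $R_p$ on $H_n(\Delta)$. For $z\in H_n(\Delta)$ let $\overline Q_\varepsilon(z)$ be the minimum of \eqref{expand} over all lifts of $z$. Dropping the terms with $\dim\tau\leq n-2$ gives a lower bound for $\overline Q_\varepsilon$, and Lemma \ref{lift} gives an upper bound. Together they show that
$$\overline Q_\varepsilon=Q+\varepsilon R_p+O(\varepsilon^2).$$
By \eqref{min}, $G(e_0+\varepsilon e_p)$ is the minimum of $\overline Q_\varepsilon$ on the hyperplane $\langle\gamma,z\rangle=1$. Since $Q$ is positive definite, this minimum is $Q(c)+\varepsilon R_p(c)+O(\varepsilon^2)$. $\square$

\subsection*{The sum of the slopes.}
For a function $\Phi$ on the cones around $e_0$ put
$$\Lambda\Phi=(E_0^2)\,\partial_{e_0}\Phi+\sum_p\partial_{e_p}\Phi,$$
where the derivatives are taken at $e_0$. The operator $\Lambda$ satisfies the chain rule. For a section $m$ of $\overline{\cM}_{\cS}$ along $E_0$, considered as a piecewise linear function, we have $\Lambda m=\deg\cO(m)|_{E_0}$.

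Let $\dim\tau=n-1$. Then $Z_\tau\to E_0$ is a family of nodal curves. The $n$-cells $\sigma\supset\tau$ give disjoint sections $Z_\sigma$ which lie in its smooth locus. The divisor
$$P_\tau=\sum_\sigma[\sigma:\tau]\,c_\sigma Z_\sigma$$
has degree zero on the fibers. On the minimal resolution of $Z_\tau$ choose a real vertical divisor $V_\tau$ such that $P_\tau+V_\tau$ is orthogonal to all components of all fibers. Put
$$\hat h(P_\tau)=-(P_\tau+V_\tau)^2.$$
This is the N\'eron--Tate pairing of $P_\tau$ with itself. It is nonnegative by the Hodge index theorem.

\begin{prop}\label{vertex}
We have
$$\Lambda G=-\sum_{\dim\tau=n-1}\vol(\tau)\,\hat h(P_\tau)\ \leq\ 0.$$
\end{prop}

\pf Along the section $Z_\sigma$ we have $m_j=\sum_ix_{ji}$. So, by \eqref{normal} and \eqref{facet},
$$\Lambda\vol(\sigma)=\sum_j\partial_j\vol(\sigma)\,\deg\cO(m_j)=\sum_{\tau\subset\sigma}\vol(\tau)\,(Z_\sigma^2)_{Z_\tau},$$
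where $\tau$ runs over the facets of $\sigma$. By homogeneity $\partial_{e_0}G=\sum c_\sigma^2\,\partial_{e_0}\vol(\sigma)$. Using Lemma \ref{deriv} and the disjointness of the sections we get
$$\Lambda G=\sum_{\dim\tau=n-1}\vol(\tau)\Big(P_\tau^2+\sum_p\mathcal E_{\tau,p}(c)\Big).$$

It remains to identify the expression in brackets, which is a standard computation (compare \cite{Zh}). The fibers of $Z_\tau$ outside the points $p$ are smooth. The dual graph of the resolved fiber over $p$ is the subdivision of $\Gamma_\tau$ into edges of length one. The coefficients of $V_\tau$ form a function on the vertices of this graph, and its Laplacian is the multidegree of $P_\tau$. Up to sign, the gradient of this function is the solution of \eqref{cycle} with the least norm. Summation by parts gives $P_\tau\cdot V_\tau=\sum_p\mathcal E_{\tau,p}(c)$. Finally, $(P_\tau+V_\tau)^2=P_\tau^2+P_\tau\cdot V_\tau$. $\square$

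\section{Superharmonicity and its consequences}

\subsection*{Proof of Theorem \ref{main}.}
Compactifying $f$, we may assume that $C$ is projective. Apply Proposition \ref{model}. By Lemma \ref{degree}, passing to the new family replaces $\|\gamma\|$ with a constant multiple of its pullback to $C'$. Continuity and superharmonicity can be checked after a finite extension of $K$ and a finite surjective map of curves \cite{Th}. So we may assume that $f$ has a split polystable model $\cX\to\cS$. We call the points of $C$ given by the horizontal components of $E$ \textit{punctures}, and first remove them from $U$.

The skeleton $T$ of $\cS$ is the subset of the cone complex on which a uniformizer of $K$ has value $1$. It is a finite graph with an infinite leg for each puncture. Let $x\mapsto y(x)$ be the retraction onto $T$. The skeleton of $\cX$ maps to $T$ with fibers $\Delta(y)$, compatibly with the retractions. By \cite[Theorem 5.2]{Be} the fiber of $f$ over $x$, as well as the geometric fiber, maps to $\Delta(y(x))$ by a homotopy equivalence. So, by proper base change, $R^nf_*\bR$ is the pullback of the corresponding sheaf on $T$. The latter is constant on the open edges, and its generization maps are the maps $\kappa^*$.

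Hence $\gamma$ gives a class in $H^n(\Delta(y(x)))$ for each $x\in U$. The norm of this class is a function on $U$ which locally factors through $T$. At a point of type $2$ it equals $\|\gamma\|_x$. Indeed, after a finite extension a polystable model has a projective semistable subdivision \cite{KKMS}, and $Q$ does not change under subdivisions. This function is continuous by Lemma \ref{deriv}. Its zero set is open and closed because the maps $\kappa^*$ are injective. Suppose that the zero set is empty.

Put $\Phi=\|\gamma\|^{-2/n}$. By Theorem \ref{cone} it is concave along the edges. Let us consider the vertex given by $E_0$. Denote by $\mu_0$ and $\mu_p$ the multiplicities in the special fiber of $E_0$ and of the second branch at $p$ (so $\mu_p=0$ for a horizontal branch). The unit tangent vector of the edge of $p$ is $\mu_0e_p-\mu_pe_0$, and $\sum_p\mu_p=-\mu_0E_0^2$. The function $\Phi=G^{1/n}$ is homogeneous of degree one. So the sum of its outgoing slopes is
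$$\sum_p\big(\mu_0\,\partial_{e_p}\Phi-\mu_p\,\partial_{e_0}\Phi\big)=\mu_0\,\Lambda\Phi=\frac{\mu_0}{n}\,G(e_0)^{\frac1n-1}\,\Lambda G .$$
It is nonpositive by Proposition \ref{vertex}. Thus $\Phi$ is superharmonic away from the punctures.

Finally, suppose that the original set $U$ contains a puncture. Then $\Phi$ is positive and concave on an infinite ray leading to it. So $\Phi$ is nondecreasing along this ray. Therefore $\|\gamma\|$ has a finite limit at the puncture, and $\Phi$ extends to a superharmonic function there. The last statement of the theorem follows because $-\log$ is convex and decreasing. $\square$

\subsection*{Proof of Corollary \ref{schwarz}.}
A superharmonic function on an annulus is concave along its skeleton. For a positive concave function $\Phi$ on $(a,b)$ and $r<s$ we have
$$\frac{b-s}{b-r}\leq\frac{\Phi(s)}{\Phi(r)}\leq\frac{s-a}{r-a}.$$
It remains to put $\Phi=\|\gamma\|^{-2/n}$. $\square$

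\subsection*{Proof of Corollary \ref{finite}.}
Replace $X$ with the closure of a smooth $q$-dimensional complete intersection of ample divisors in the generic fiber. By the weak Lefschetz theorem the hypothesis is preserved. So we may assume that $q=n$.

Pullback along an alteration is injective on $\ell$-adic cohomology. Hence the monodromy seminorm is a norm on $V\otimes\bR$. Let $H$ be its Gram matrix in a local basis of $V$. It is enough to show that $H$ is locally constant. Indeed, then the monodromy group preserves a lattice and a positive definite form, so it is finite. This can be checked after passing to a split polystable model, on the graph $T$.

The function $\psi=\log\det H$ does not depend on the basis. Take a point inside an edge. Choose a basis $\gamma_i$ of $V\otimes\bR$ such that, at this point, $H$ is the identity matrix and $H'$ is diagonal. Put $\varphi_i=\|\gamma_i\|^2$. By \eqref{ode}, at this point
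\begin{equation}\label{det}
\psi''=\sum_i\big(\varphi_i''-\varphi_i'^2\big)\geq\frac1n\sum_i\varphi_i'^2 .
\end{equation}
So $\psi$ is convex on the edges. At a vertex choose an orthonormal basis. Then each slope of $\psi$ is the sum of the slopes of the $\varphi_i$. So the sum of the outgoing slopes of $\psi$ is nonnegative by Proposition \ref{vertex}.

Along each leg all norms are nonincreasing, and hence so is $\psi$. Therefore $\psi$ attains its maximum on $T$, and by the maximum principle it is constant. Now \eqref{det} shows that $H'=0$ on all edges. $\square$

\begin{rem}
Corollary \ref{finite} fails for smooth proper analytic families which are not projective. Let $J=\mathbb G_m^{\an}/t^{\bZ}$ be a Tate curve and $g\in SL_2(\bZ)$ be an element of infinite order. Take the quotient of $J^2\times\mathbb G_m^{\an}$ by the automorphism $(g,t)$. It is smooth and proper over $J$, and its monodromy on the first homology of the Berkovich fiber is $g$.
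\end{rem}

\end{document}
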